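# A weak defect line does not pin the directed polymer in two space dimensions

Claude

*Autonomous unpublished manuscript*

*Summary.* We study the slow bond problem one dimension higher. A directed polymer in $2+1$ dimensions, with Gaussian steps and a Gaussian environment of finite range, collects a reward $\varepsilon$ at each visit to a fixed column. Without the environment, every $\varepsilon>0$ pins the polymer. We prove that any nonzero amount of disorder makes the critical value of $\varepsilon$ strictly positive. We also show that the polymer is superdiffusive by a factor that exceeds every power of the logarithm, and that the distance between two polymers in the same environment is tight. The proofs rest on the log-concavity of the averaged path law.

## 1. Introduction

Can an arbitrarily weak defect, confined to a line, change the growth rate of a disordered system? For the totally asymmetric exclusion process this is the slow bond problem of Janowsky and Lebowitz [JL]. Seppäläinen [Se] proved that the macroscopic effect of a slow bond is governed by one number, the time constant of a planar last-passage model with a reinforced diagonal. He asked whether every reinforcement changes this constant. Basu, Sidoravicius and Sly [BSS] showed that it does. The change is smaller than any power of the reinforcement [SSZ], in keeping with the belief that $1+1$ is the critical dimension.

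In $2+1$ dimensions the same question concerns a flux line near a columnar defect in an impure superconductor. If the bulk is clean, every attractive column captures the line, because planar random walk is recurrent. Tang and Lyuksyutov [TL], Balents and Kardar [BK], and Hwa and Nattermann [HN] predicted that bulk disorder reverses this conclusion, so that a weak column leaves the free energy unchanged.

We prove this prediction for the Gaussian directed polymer, at every positive temperature and for arbitrarily weak disorder. We do not treat lattice models or zero temperature.

There are two obstacles. First, the disorder must make the path transient, and to our knowledge no superdiffusive lower bound was available in $2+1$ dimensions for short-range disorder. Second, a bound at one time is not enough. We need to control the probability of $k$ visits to the column, uniformly in $k$.

Both obstacles are overcome through one observation. Seen from the polymer, the environment and the path have a jointly log-concave law. This has two consequences.

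- All $k$-point densities of the path are bounded in terms of the mean distance between two paths in the same environment.
- If two such paths are often far apart, then it is exponentially unlikely that one region beats all distant regions by a wide margin.

We show that wide margins can be produced cheaply, by planting a favorable stretch of environment. So the two paths are close, and the $k$-point densities are small. The cost of a favorable stretch is estimated by an induction on scales that is specific to two dimensions.

We mention some related work. Alexander and Yıldırım [AY] studied the $1+1$ dimensional lattice polymer with a defect line. Our model without the defect is that of Petermann [Pe], who proved superdiffusivity in $1+1$ dimensions, and of Mejane [Me], who bounded the wandering exponent by $3/4$. Lacoin [La2] proved superdiffusivity in higher dimensions for environments with slowly decaying correlations. In $2+1$ dimensions the lattice polymer is in the localized phase at all temperatures [La1]; see [BN] for sharp free energy estimates. In that phase Bates and Chatterjee [BC] proved concentration of the endpoint in a bounded region for a positive density of times. Tightness around a single favorite point has been proved for solvable models in $1+1$ dimensions [CN, DZ].

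The main result is Theorem 2.3. It is stated in Section 2, after the log-concavity result (Theorem 2.1) and the localization result (Theorem 2.2) that lead to it. Sections 3–5 contain the proofs.

## 2. Results

Let $\omega_1,\omega_2,\dots$ be independent copies of a centered stationary Gaussian field on $\mathbf R^2$ with continuous sample paths. We assume that the covariance $R(p)=E[\omega_1(0)\omega_1(p)]$ satisfies
$$R\ge0,\qquad R(0)>0,\qquad R\text{ has compact support.}\tag{2.1}$$
An example is white noise convolved with a smooth nonnegative bump. The inverse temperature is absorbed in $R$. Constants $c,C\in(0,\infty)$ depend only on $R$ and may change from line to line.

Let $E_0$ denote expectation for the random walk $x=(x_1,\dots,x_n)$ in $\mathbf R^2$ with $x_0=0$ and standard Gaussian steps. Put
$$H(x)=\sum_{t=1}^n\omega_t(x_t),\qquad Z_n=E_0[e^{H}],\qquad \langle F\rangle=Z_n^{-1}E_0[Fe^{H}].$$
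Given $\omega$, let $x$ and $x'$ be independent samples from the polymer measure $\langle\cdot\rangle$, and set $z=x'-x$. We write $\langle\cdot\rangle'$ for the average over $x'$ alone. The symbols $P$ and $E$ refer to the joint law of $(\omega,x,x')$, which depends on $n$.

### 2.1. The polymer without a defect

For times $0=t_0<t_1<\dots<t_k\le n$, write $\ell_i=t_i-t_{i-1}$.

**Theorem 2.1.** *Under $P$ the path $x$ has a log-concave density. For every measurable function $U$ on $(\mathbf R^2)^n$ that is bounded or nonnegative,*
$$E\left[\frac1{\langle e^{-U(x'-x)}\rangle'}\right]\le \exp E[U(z)].\tag{2.2}$$
*The joint density of $(x_{t_1},\dots,x_{t_k})$ under $P$ is bounded by*
$$\prod_{i=1}^k\left(\frac{E|z_{t_i}-z_{t_{i-1}}|}{\ell_i}\right)^2.\tag{2.3}$$

**Theorem 2.2.** *For all $0\le t\le n$ and $u\ge1$,*
$$P\{|x_t-x_t'|>u\}\le C\exp\{-c(\log u)^{1/3}\}.\tag{2.4}$$

Thus at each time the polymer measure concentrates within a bounded distance of a single point, uniformly in $n$. This point depends on the environment, and it moves faster than a random walk.

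**Corollary 2.1.** *For all $n$ and all $t_1<\dots<t_k\le n$, the joint density of $(x_{t_1},\dots,x_{t_k})$ under $P$ is bounded by*
$$\prod_{i=1}^k \frac{C}{\ell_i}\exp\{-c(\log \ell_i)^{1/3}\}.\tag{2.5}$$
*In particular, for some $c'>0$,*
$$\lim_{n\to\infty}P\bigl\{|x_n|\le \sqrt n\,\exp(c'(\log n)^{1/3})\bigr\}=0.\tag{2.6}$$

### 2.2. The defect line

Let $N_n$ be the number of times $1\le t\le n$ with $|x_t|\le1$, and let
$$Z_n^\varepsilon=E_0[e^{H+\varepsilon N_n}].$$
The critical strength of the defect is
$$\varepsilon_c=\sup\Bigl\{\varepsilon\ge0:\ \lim_{n\to\infty}n^{-1}\log (Z_n^\varepsilon/Z_n)=0\ \text{ a.s.}\Bigr\}.$$
It plays the role of $1-r^*$ in [Se]. When $\omega\equiv0$, recurrence gives $\varepsilon_c=0$.

**Theorem 2.3.** *For every covariance that satisfies (2.1),*
$$0<\varepsilon_c<\infty .$$
*Moreover, there is $\varepsilon_0>0$ such that*
$$E[Z_n^{\varepsilon_0}/Z_n]=E[e^{\varepsilon_0N_n}]\le2\quad\text{for all }n.\tag{2.7}$$

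A weak defect also leaves the behavior of the path intact. Let $P^\varepsilon$ be the law of the path with Hamiltonian $H+\varepsilon N_n$, averaged over $\omega$.

**Corollary 2.2.** *Let $0\le\varepsilon\le\varepsilon_0/2$. Then $P^\varepsilon\{N_n\ge k\}\le2e^{-\varepsilon_0k/2}$ for all $n$ and $k$, and (2.6) holds under $P^\varepsilon$.*

### 2.3. Remarks

*The role of the dimension.* The arguments of Section 3 work in any dimension. Two dimensions are essential in Lemma 4.3, where the $n$ terms of a martingale variance balance the area of order $n$ that the path explores.

*The rate.* One expects a power of $n$ in place of $\exp(c'(\log n)^{1/3})$ in (2.6). We do not prove this. Theorem 2.3 needs only that the factors in (2.5) are summable in $\ell_i$.

*The Gaussian assumptions.* Gaussian steps in continuous space provide an exact shear symmetry. The Gaussian environment provides log-concavity.

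## 3. Proof of Theorem 2.1

For paths $x,z$ started at the origin, put
$$(x,z)=\sum_{t=1}^n(x_t-x_{t-1})\cdot(z_t-z_{t-1}),\qquad Q(x)=\tfrac12(x,x).$$
For a deterministic path $b$, the sheared environment $\omega^b_t=\omega_t(b_t+\cdot\,)$ has the same law as $\omega$.

We first record a well-known consequence [SVBO]. Let $b$ have increments $\lambda\in\mathbf R^2$ at the times in $(s,t]$ and no other increments. A change of variables gives
$$\langle e^{\lambda\cdot(x_t-x_s)}\rangle=e^{(t-s)|\lambda|^2/2}\,Z_n(\omega^b)/Z_n(\omega).$$
So the logarithm of the left side has mean $(t-s)|\lambda|^2/2$. Add the identities for $\lambda$ and $-\lambda$, divide by $|\lambda|^2$, and let $\lambda\to0$ along each coordinate axis. Fatou's lemma gives
$$E|z_t-z_s|^2\le4(t-s).\tag{3.1}$$

We use Prékopa's theorem [Pr]: if a jointly log-concave function is integrated over some of its variables, against Lebesgue measure or a Gaussian measure, the result is log-concave in the remaining variables. For Gaussian measures in infinite dimensions see [Bo].

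Define
$$q_U(x)=E\left[\frac{e^{H(x)-Q(x)}}{\int e^{H(x+z)-Q(x+z)-U(z)}\,dz}\right],$$
where $x$ is now a deterministic path. Then $q_0$ is the density of the path under $P$, and $\int q_U(x)\,dx$ is the left side of (2.2). Shearing the environment by $x$ gives
$$q_U(x)=E\left[\left(\int e^{H(z)-H(0)-(x,z)-Q(z)-U(z)}\,dz\right)^{-1}\right].\tag{3.2}$$

Suppose $U$ is bounded, and replace it by $\lambda U$ with $\lambda\in\mathbf R$. For each $z$, the exponent in (3.2) is affine in $(\omega,x,\lambda)$. By Hölder's inequality, the quantity inside the expectation is jointly log-concave in these variables. Hence $q_{\lambda U}(x)$ is log-concave in $(x,\lambda)$. In particular $q_0$ is log-concave.

It also follows that $\lambda\mapsto\log\int q_{\lambda U}(x)\,dx$ is concave. This function vanishes at $0$, where its derivative is $E[U(z)]$. That proves (2.2) for bounded $U$. Monotone convergence extends it to $U\ge0$.

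For (2.3), let $\delta_i=E|z_{t_i}-z_{t_{i-1}}|$ and
$$U(z)=\sum_{i=1}^k\delta_i^{-1}|z_{t_i}-z_{t_{i-1}}|.$$
By (2.2), $\int q_U\le e^k$. Let $b$ be linear on each $[t_{i-1},t_i]$, with total increment $v_i$ there, and constant after $t_k$. If $|v_i|\le\ell_i/\delta_i$ for all $i$, then $|(b,z)|\le U(z)$ for all $z$. So (3.2) gives
$$q_U(x+b)\ge q_0(x).$$
Fix the values $x_{t_1},\dots,x_{t_k}$. Integrate this inequality over the other coordinates of $x$ and over the admissible $v_1,\dots,v_k$. The map from these variables to $x+b$ is injective with Jacobian one. Therefore the joint density at the fixed values, multiplied by $\prod_i\pi(\ell_i/\delta_i)^2$, is at most $e^k$. Since $e<\pi$, (2.3) follows. ∎

## 4. Proof of Theorem 2.2

### 4.1. Point-to-point partition functions

We use Gaussian concentration in the following form. If $F$ is the logarithm of a partition function that involves $n$ layers of the environment, then
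$$E e^{\theta(F-EF)}\le e^{\theta^2R(0)n/2}\qquad\text{for all }\theta\in\mathbf R.\tag{4.1}$$

Let $W_{s,t}(p,q)$ be the average of $\exp\sum_{s<i\le t}\omega_i(x_i)$ over the Gaussian walk conditioned on $x_s=p$ and $x_t=q$. Put $W_n=W_{0,n}(0,0)$. By shear invariance, $W_{s,t}(p,q)$ has the law of $W_{t-s}$. Likewise, if the paths are restricted to a tube of fixed radius around the line segment from $(s,p)$ to $(t,q)$, the law does not depend on $(p,q)$.

With $g_v$ the centered Gaussian density of covariance $vI$,
$$W_n=\int W_{0,t}(0,p)\,W_{t,n}(p,0)\,g_v(p)\,dp,\qquad v=t(n-t)/n.\tag{4.2}$$
Let $m_n=E\log W_n$. By Jensen's inequality, $0\le m_n\le R(0)n/2$ and $m_n$ is superadditive. Set
$$f=\lim_n \frac{m_n}n=\sup_n \frac{m_n}n,\qquad a_n=fn-m_n,\qquad M_n=E\log Z_n .$$
Then $a_n$ is nonnegative, subadditive and $o(n)$. Define
$$\psi_n(\theta)=\log Ee^{\theta(\log W_n-m_n)},\qquad \Lambda_n(\theta)=\psi_n(\theta)-\theta a_n=\log Ee^{\theta(\log W_n-fn)}.$$
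For $0<\theta\le1$, (4.2) and the concavity of $w\mapsto w^\theta$ show that $\Lambda_n(\theta)$ is superadditive in $n$. Also $\Lambda_n(\theta)\ge-fn$.

Positivity of $\Lambda_s(\theta)$ means that the environment can beat the bulk free energy by an amount $y$ with probability about $e^{-\theta y}$. Our first goal is to show that this happens for very small $\theta$.

**Proposition 4.1.** *For every sufficiently large $N$ there is $s\le N$ such that $\Lambda_s(\theta)\ge1$ for $\theta=\exp\{-c(\log N)^{1/3}\}$.*

We begin with three convexity and tail facts. Let $\xi$ be a logistic random variable, $P\{\xi>y\}=(1+e^y)^{-1}$, independent of everything else.

**Lemma 4.1.**

(a) *The ratio $\psi_n(\theta)/\theta^2$ is nondecreasing in $\theta>0$.*

(b) *The function $y\mapsto P\{\log W_n+\xi>y\}$ is log-concave.*

(c) *If a random variable $Y$ satisfies $Ee^{\theta Y}\ge e^{j+1}$ with $\theta>0$ and $j\ge0$, then $P\{Y>y\}\ge e^{-2\theta y}$ for some $y\ge j/\theta$.*

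*Proof.* (a) Chen [Ch] proved that $\theta^{-1}\log Ee^{\theta F}$ is convex in $\theta$ whenever $F$ is a convex Lipschitz function of a standard Gaussian vector. For $\theta>0$ this can be read from the Boué–Dupuis formula [BD],
$$\theta^{-1}\log Ee^{\theta F(B_1)}=\sup_{u\text{ adapted}}E\Bigl[F\Bigl(B_1+\theta\int_0^1u_s\,ds\Bigr)-\frac\theta2\int_0^1|u_s|^2ds\Bigr],$$
where $B$ is a Brownian motion. By finite-dimensional approximation, the result applies to $F=\log W_n-m_n$. So $\psi_n(\theta)/\theta$ is convex and vanishes at $0+$, which gives (a).

(b) The probability equals $E[W_n/(W_n+e^y)]$. Expand the numerator as an integral over paths and shear as in (3.2). The result is
$$\int E\left[\left(\int e^{H(z)-H(0)-(x,z)-Q(z)}\,dz+c_n\,e^{y-H(0)+Q(x)}\right)^{-1}\right]dx,$$
where $x$ and $z$ run over paths that end at $0$ and $c_n$ is a normalizing constant. The integrand is jointly log-concave in $(\omega,x,y)$, and Prékopa's theorem applies.

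(c) Otherwise $Ee^{\theta Y}=\int\theta e^{\theta y}P\{Y>y\}\,dy\le e^j+e^{-j}<e^{j+1}$. ∎

Define the fluctuation scale $\sigma_n>0$ by
$$\psi_n(1/\sigma_n)=1.$$
The term $\omega_n(0)$ in $\log W_n$ is independent of the rest. This fact, (4.1) and Lemma 4.1(a) give
$$c\le\sigma_n\le C\sqrt n,\qquad \operatorname{Var}(\log W_n)\le2\sigma_n^2.\tag{4.3}$$

### 4.2. Predicting the path from half of the environment

For a probability measure $\rho$ on $\mathbf R^2$, write
$$R[\rho]=\iint R(p-q)\,\rho(dp)\rho(dq).$$
The next lemma says that a random point cannot select a large value of a field unless its location can be predicted from that field.

**Lemma 4.2.** *Let $V$ be a random function on $\mathbf R^2$ such that $V(p)+|p|^2/2$ is convex and $Ee^{V(p)/\sigma}\le e$ for every $p$. Let $X$ be a random point, and let $\rho$ be its conditional law given a $\sigma$-field for which $V$ is measurable. Then*
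$$EV(X)\le1+\sigma\log\bigl(C(1+E|X|)^2\,ER[\rho]\bigr).$$

*Proof.* Let $\varphi$ be the uniform density on a centered disk of radius at most one. By (2.1) we can choose the disk so small that $\varphi*\varphi\le CR$. Convexity gives
$$V\le1+V*\varphi.\tag{4.4}$$
So with $\tilde\rho=\rho*\varphi$ we have $EV(X)\le1+E\int V\tilde\rho$ and $\int\tilde\rho^2\le CR[\rho]$.

Let $w=1+E|X|$ and $\chi(p)=e^{-|p|/w}/(2\pi w^2)$. The entropy inequality and Jensen's inequality give
$$\frac1\sigma\int V\tilde\rho\le\log\int\tilde\rho^2+\int\tilde\rho\log\frac1\chi+\log\int e^{V/\sigma}\chi .$$
The three terms on the right have means at most $\log(CER[\rho])$, $\log(2\pi w^2)+1$ and $1$. ∎

The convexity hypothesis holds for the logarithm of any function of the form $g_1*\nu$ with $\nu$ a positive measure. It is preserved when a convex function is added. All our applications are of this kind.

Let $\bar\sigma_n=\max\{2,\sigma_1,\dots,\sigma_n\}$. Part (a) of the next lemma is a variance bound of the type found in [WA, NP]. Part (b) compares the bias $a_n$ with the fluctuations, as in [Al]. What matters here is that the loss in (b) is $\log\bar\sigma_n$ and not $\log n$.

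**Lemma 4.3.** *For all $n\ge1$,*

(a) $\sigma_n\ge c(\log n)^{1/3}$;

(b) $a_n\le Cn\sum_{k>n}k^{-2}\,\bar\sigma_k\log\bar\sigma_k$, *and in particular* $a_n\le C\sqrt n\log(2n)$;

(c) $M_n\le fn+C\sqrt n\log(2n)$.

*Proof.* In the proofs of (a) and (b), the path $x$ is sampled from the polymer measure that corresponds to $W_n$, with $n\ge2$. For $0<t<n$, shearing gives
$$\langle e^{\lambda\cdot x_t}\rangle=e^{v|\lambda|^2/2}\,W_n(\omega^b)/W_n(\omega),\qquad v=t(n-t)/n,\tag{4.5}$$
for a deterministic tent-shaped path $b$. Apply this to $\lambda$ and $-\lambda$. The maximum of two copies of $\log W_n$ has mean at most $m_n+\sqrt2\sigma_n$, however they are coupled. Hence
$$E|\lambda\cdot x_t|\le E\log\langle e^{\lambda\cdot x_t}+e^{-\lambda\cdot x_t}\rangle\le t|\lambda|^2/2+C\sigma_n .$$
Choosing $|\lambda|^2=\sigma_n/t$ gives
$$E|x_t|\le C\sqrt{t\sigma_n}.\tag{4.6}$$

Let $\mathcal F_t$ be generated by $\omega_1,\dots,\omega_t$. Let $\rho_t$ be the conditional law of $x_t$ given $\mathcal F_{t-1}$, and $\rho_t'$ its conditional law given $\omega_{t+1},\dots,\omega_n$.

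Given $\mathcal F_{t-1}$, the variable $\int\omega_t\,d\rho_t$ is centered Gaussian with variance $R[\rho_t]$. By Gaussian integration by parts, its conditional covariance with $\log W_n$ also equals $R[\rho_t]$. By Cauchy–Schwarz, the $t$th increment of the martingale $E[\log W_n\mid\mathcal F_t]$ has conditional variance at least $R[\rho_t]$. The same argument applies with time reversed. Thus
$$\sum_{t=1}^{n-1}ER[\rho_t]\le2\sigma_n^2,\qquad \sum_{t=1}^{n-1}ER[\rho_t']\le2\sigma_n^2.\tag{4.7}$$

(a) By (4.6), a centered disk of area $Ct\sigma_n$ has expected mass at least $1/2$ under $\rho_t*\varphi$. So
$$ER[\rho_t]\ge c\,E\int(\rho_t*\varphi)^2\ge \frac{c}{t\sigma_n}.$$
Now (4.7) gives $\sigma_n^3\ge c\log n$.

(b) Put
$$A(p)=\log W_{0,t}(0,p)-\omega_t(p)-m_t,\qquad B(p)=\log W_{t,n}(p,0)-m_{n-t}.$$
The field $A$ is $\mathcal F_{t-1}$-measurable, and $B$ depends only on $\omega_{t+1},\dots,\omega_n$. Both satisfy the hypotheses of Lemma 4.2 with $\sigma=\bar\sigma_n$. For $A$, note that removing the independent centered term $\omega_t(p)$ can only decrease exponential moments.

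By (4.2) and Jensen's inequality,
$$a_t+a_{n-t}-a_n=E\log\int e^{A+\omega_t+B}g_v\le E\bigl[A(x_t)+\omega_t(x_t)+B(x_t)\bigr].$$
Integration by parts gives $E\omega_t(x_t)=R(0)-ER(x_t-x'_t)\le R(0)$. So Lemma 4.2 and (4.6) bound the right side by
$$C+\bar\sigma_n\log\bigl(Cn\bar\sigma_nER[\rho_t]\bigr)+\bar\sigma_n\log\bigl(Cn\bar\sigma_nER[\rho'_t]\bigr).$$
Average over $t$, using (4.7) and the concavity of the logarithm. The factor $n$ cancels. With $S_n=a_1+\dots+a_n$, we obtain
$$\frac{2S_{n-1}}{n-1}-a_n\le C\bar\sigma_n\log\bar\sigma_n.$$

In terms of $T_n=S_n/(n(n+1))$, this says
$$T_{n-1}-T_n\le Cn^{-2}\bar\sigma_n\log\bar\sigma_n.$$
Since $a_n=o(n)$, we have $T_n\to0$, so we may sum these inequalities from $n+1$ to infinity. Summing $a_n\le a_t+a_{n-t}$ over $0\le t\le n$ gives $a_n\le2nT_n$. This proves the first bound in (b). The second follows from (4.3).

(c) Now sample $x$ from the measure with free endpoint. Since $M_n\ge0$,
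$$E|x_n|\le E\log\langle e^{|x_n|}\rangle\le\log E\,E_0[e^{H+|x_n|}]\le Cn .$$
With $A$ defined as above for $t=n$,
$$M_n-m_n=E\log\int e^{A+\omega_n}g_n\le EA(x_n)+R(0).$$
Apply Lemma 4.2 with $\sigma=C\sqrt n$ and $R[\rho]\le R(0)$. ∎

### 4.3. Proof of Proposition 4.1

We regularize $\sigma_n$ by setting
$$\sigma^*(\ell)=\max_{k\ge1}\,\sigma_k\min\{1,(\ell/k)^{2/3}\}.$$
By (4.3), the maximum is attained and $\sigma^*(\ell)\le C\sqrt\ell$. The function $\sigma^*$ is nondecreasing, and it tends to infinity by Lemma 4.3(a).

For large $\ell$, $m\le\ell$ and $k>m$, we have $\bar\sigma_k\le\sigma^*(\ell)(k/m)^{2/3}$. So Lemma 4.3(b) gives
$$a_m\le C_0\,\sigma^*(\ell)\log\sigma^*(\ell)\qquad\text{for }m\le\ell .\tag{4.8}$$

Call $N$ *good* if $\sigma^*(N)=\sigma_k$ for some $k\le N$. If $k$ attains the maximum that defines $\sigma^*(\ell)$, then $N=\max\{k,\ell\}$ is good and
$$\sigma^*(N)=\sigma^*(\ell)(N/\ell)^{2/3}.\tag{4.9}$$
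In particular there are arbitrarily large good numbers.

Let $N$ be large and good. Write $\sigma=\sigma^*(N)=\sigma_k$ with $k\le N$, and put
$$\theta=(C_0+1)\,\frac{\log\sigma}{\sigma}.$$
By Lemma 4.1(a) and (4.8),
$$\Lambda_k(\theta)\ge\theta^2\sigma^2-\theta a_k\ge1.\tag{4.10}$$
A longer polymer can choose among many places to find such a favorable stretch. This increases the bias $a_\ell$, and by (4.8) the fluctuations must increase too.

**Lemma 4.4.** *There is a constant $C_1$ with the following property. If $N$ is large and good, $\sigma=\sigma^*(N)$, $j=\lceil C_1\log^2\sigma\rceil$ and $\ell=\lceil e^{16j}\rceil N$, then $\sigma^*(\ell)\ge2\sigma$.*

*Proof.* Suppose that $\sigma^*(\ell)<2\sigma$, and set $r=(j+1)k\le\ell$. By (4.8) and Lemma 4.3(a),
$$a_r,\ a_\ell\le C\sigma\log\sigma,\qquad\sigma_r\le2\sigma,\qquad\log r\le C\sigma^3.\tag{4.11}$$
The constants $C$ in this proof do not depend on $C_1$. So if $C_1$ is large, then $\theta a_r\le j$.

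*A tail bound at a prescribed level.* Let $Y=\log W_r-fr+\xi$ and $h(y)=-\log P\{Y>y\}$. The function $h$ is convex by Lemma 4.1(b). Since $h(Y)$ is exponential with mean one, Jensen's inequality gives $h(-a_r)\le1$.

By (4.10) and superadditivity, $Ee^{\theta Y}\ge e^{j+1}$. So Lemma 4.1(c) provides $y\ge j/\theta$ with $h(y)\le2\theta y$. Convexity on $[-a_r,y]$ now yields
$$h(j/\theta)\le1+2\theta(j/\theta+a_r)\le5j.$$
Since $P\{\xi>6j\}\le e^{-6j}$ and $\theta$ is small,
$$P\{\log W_r\ge fr+j/(2\theta)+1\}\ge2e^{-6j}.$$

*Restriction to a tube.* Let $K=e^j$. Let $\widetilde W$ denote the partition function restricted to the tube of radius $2K\sqrt r$. A path from $0$ to $0$ that leaves the tube has a coordinate of absolute value greater than $K\sqrt r$ at some time. By (4.5) with $|\lambda|=K/\sqrt r$, the difference $W_r-\widetilde W_r$ is at most $e^{-K^2/2}$ times a sum of $4r$ copies of $W_r$.

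Each copy exceeds $e^{fr+K^2/4}$ with probability at most $e^{1-K^2/(8\sigma)}$. For large $\sigma$, the number $K$ exceeds any fixed power of $\sigma$. So (4.11) shows that $W_r-\widetilde W_r\le e^{fr}$ outside an event of probability $e^{-6j}$. Thus
$$\alpha:=P\{\log\widetilde W_r\ge fr+j/(2\theta)\}\ge e^{-6j}.$$

*Choosing among many tubes.* Let $\gamma$ be the law of $(x_\ell,x_{\ell+r})$ for the Gaussian walk conditioned on $x_0=x_{2\ell+r}=0$. Jensen's inequality, applied to the environment in the first and last $\ell$ layers, gives
$$m_{2\ell+r}\ge2m_\ell+E\log\int W_{\ell,\ell+r}\,d\gamma .$$
Since $m_{2\ell+r}\le f(2\ell+r)$,
$$2a_\ell\ge EG,\qquad\text{where}\quad G=\log\int W_{\ell,\ell+r}\,d\gamma-fr.\tag{4.12}$$

Let $D$ be the $\gamma$-measure of the set of $(p,q)$ for which $\log\widetilde W_{\ell,\ell+r}(p,q)\ge fr+j/(2\theta)$. Then $ED=\alpha$. The tubes of $(p,q)$ and $(p',q')$ have independent environments if $|q-p|\le K\sqrt r$, $|q'-p'|\le K\sqrt r$ and $|p-p'|>7K\sqrt r$. Hence
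$$\operatorname{Var}D\le CK^2r/\ell+Ce^{-K^2/2}\le e^{-13j}.$$
So $D\ge\alpha/2$ with probability at least $1/2$, and on that event $G\ge j/(4\theta)$.

In all cases $G\ge\int(\log W_{\ell,\ell+r}-fr)\,d\gamma$. Therefore the negative part of $G$ has mean at most $a_r+\sqrt2\sigma_r$. From (4.11) and (4.12),
$$\frac j{8\theta}\le C\sigma\log\sigma,$$
that is, $j\le C\log^2\sigma$. This is a contradiction if $C_1$ is large. ∎

To finish the proof of Proposition 4.1, start from a large good $N^{(0)}$. Given $N^{(i)}$, take $\ell$ from Lemma 4.4, and let $N^{(i+1)}$ be the good number in (4.9). With $s_i=\sigma^*(N^{(i)})$ we have $s_{i+1}\ge2s_i$ and
$$\log\frac{N^{(i+1)}}{N^{(i)}}\le C\log^2s_i+\frac32\log\frac{s_{i+1}}{s_i}.$$
Sum these inequalities and use $s_{i+1}\le C\sqrt{N^{(i+1)}}$. This gives $\log N^{(i+1)}\le C\log^3s_i$.

So $s_i\ge\exp\{c(\log N)^{1/3}\}$ whenever $N^{(i)}\le N<N^{(i+1)}$. Now apply (4.10) to $N^{(i)}$. Since $\Lambda_k$ is convex and vanishes at $0$, the inequality $\Lambda_k(\theta)\ge1$ persists when $\theta$ is increased. ∎

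### 4.4. Planting a favorable stretch

We first prove localization under the hypothesis that $r$ additional layers add little more than $fr$ to the free energy:
$$M_n-M_{n-r}\le fr+r^{3/4}.\tag{4.13}$$
Here $M_0=0$. Section 4.5 shows that the hypothesis holds for all large $r$.

**Proposition 4.2.** *There is $r_0$ such that, if $r_0\le r\le n$ and (4.13) holds, then for all $0\le t\le n-r$,*
$$P\{|z_t|>20r^2\}\le C\exp\{-c(\log r)^{1/3}\}.$$

*Proof.* All estimates below hold for large $r$, uniformly in $n$ and $t$.

*Step 1. The favorable stretch.* Proposition 4.1 gives $s\le r^{1/5}$ with $\Lambda_s(\theta)\ge1$, where $\theta=\exp\{-c(\log r)^{1/3}\}$. By superadditivity,
$$\Lambda_r(\theta)\ge\lfloor r/s\rfloor-fs\ge1+r^{4/5}/2.$$
By Lemma 4.1(c), there is $y$ such that
$$\theta y\ge r^{4/5}/2,\qquad P\{\log W_r>fr+y\}\ge e^{-2\theta y}.$$
Comparison with (4.1) shows that $y\le Cr$.

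In this proof $\widetilde W$ denotes the restriction to the tube of radius $r^2$. A Gaussian bridge leaves this tube with probability at most $Cre^{-cr^3}$, so
$$E[W_r-\widetilde W_r]\le e^{-r^2}.\tag{4.14}$$
Consequently
$$\alpha:=P\{\widetilde W_r\ge e^{fr+y}/2\}\ge e^{-3\theta y}\ge e^{-Cr}.\tag{4.15}$$

*Step 2. The environment outside a slab.* Replace the layers $\omega_{t+1},\dots,\omega_{t+r}$ by zero. Let $Z^\circ$ be the resulting partition function, $\nu$ the resulting polymer measure, and $\mu$ the law of $(x_t,x_{t+r})$ under $\nu$. Write $P'$ and $E'$ for probability and expectation over these $r$ layers, with the other layers fixed.

For a set $\mathcal A$ of paths, define its weight by
$$w(\mathcal A)=e^{-fr}\int_{\mathcal A}\exp\Bigl\{\sum_{i=t+1}^{t+r}\omega_i(x_i)\Bigr\}\,d\nu .$$
The original polymer measure is $e^{-G}w$, where
$$G=\log(Z_n/Z^\circ)-fr=\log\int W_{t,t+r}\,d\mu-fr .$$

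Let $Z^v$ be the partition function of length $n-r$ in the environment
$$\omega_1,\dots,\omega_t,\ \omega_{t+r+1}(v+\cdot\,),\dots,\omega_n(v+\cdot\,).$$
The process $v\mapsto Z^v$ is stationary, each $Z^v$ has the law of $Z_{n-r}$, and $Z^\circ=\int Z^vg_r(v)\,dv$. Put $J=\int(\log Z^v)\,g_r(v)\,dv$. Jensen's inequality gives
$$\log Z^\circ\ge J,\qquad M_{n-r}=EJ\le E\log Z^\circ\le M_n.\tag{4.16}$$

By (4.13) and (4.16), $EG\le r^{3/4}$. The negative part of $G$ has mean at most $a_r+\sqrt2\sigma_r\le r^{3/4}$, by Lemma 4.3(b). Hence
$$P\{G>y/4\}\le 8r^{3/4}/y\le16r^{-1/20}.\tag{4.17}$$

Next we bound the displacement across the slab. For $|\lambda|=2$, let
$$D_\lambda=\log\int Z^vg_r(v-r\lambda)\,dv-J+2r.$$
Since $g_r(v-r\lambda)=e^{\lambda\cdot v-2r}g_r(v)$, Jensen's inequality gives $D_\lambda\ge0$. The same identity and (4.16) give
$$\log\int e^{\lambda\cdot(q-p)}\mu(dp,dq)\le D_\lambda .$$
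By stationarity and (4.13), $ED_\lambda=E\log Z^\circ-M_{n-r}+2r\le Cr$. Taking $\lambda$ in the four coordinate directions,
$$E\log\int e^{|q-p|}\,\mu(dp,dq)\le Cr.\tag{4.18}$$

By (4.17) and (4.18), with probability at least $1/2$ the layers outside the slab satisfy
$$P'\{G\le y/4\}\ge\tfrac12,\qquad \mu\{|q-p|>r^2\}\le e^{-r^2/2}.\tag{4.19}$$
Fix such layers.

*Step 3. Some small region has appreciable mass under $\mu$.* Call $(p,q)$ *short* if $|q-p|\le r^2$. Call it *favorable* if it is short and $\widetilde W_{t,t+r}(p,q)\ge e^{fr+y}/2$.

Let $Y$ be the $\mu$-measure of the set of favorable pairs. Then $E'Y\ge\alpha/2$. If $Y\ge\alpha/4$, then $G\ge y+\log(\alpha/8)>y/4$. So (4.19) gives $P'\{Y<\alpha/4\}\ge1/2$, and the variance of $Y$ under $P'$ is at least $\alpha^2/32$.

Short pairs with $|p-p'|>5r^2$ are favorable independently of each other. The variance of $Y$ is therefore at most the $\mu\otimes\mu$-measure of the short pairs with $|p-p'|\le5r^2$. It follows that there is a point $p_0$ for which
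$$A=\{(p,q)\text{ short}:\ |p-p_0|\le5r^2\}\quad\text{satisfies}\quad\mu(A)\ge\alpha^2/32 .$$

*Step 4. Planting.* Call a path *slow* if $(x_t,x_{t+r})$ is short and the path stays in the corresponding tube during the slab. A slow path is *close* if $|x_t-p_0|\le10r^2$, and *distant* otherwise. Consider three events.

- $\mathcal E_1$: the favorable pairs in $A$ have $\mu$-measure at least $\alpha\mu(A)/2$. This measure is at most $\mu(A)$ and has mean $\alpha\mu(A)$, so $P'(\mathcal E_1)\ge\alpha/2$.
- $\mathcal E_2$: the distant paths have weight at most $e^{y/4}$. By (4.19), $P'(\mathcal E_2)\ge1/2$.
- $\mathcal E_3$: the paths that are not slow have weight at most $1$. By (4.14), (4.19) and Markov's inequality, $P'(\mathcal E_3^c)\le e^{-r^2/3}$.

The event $\mathcal E_1$ depends on the slab environment within distance $7r^2$ of $p_0$. The event $\mathcal E_2$ depends on the slab environment beyond distance $8r^2$. So they are independent, and by (4.15),
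$$P'(\mathcal E_1\cap\mathcal E_2\cap\mathcal E_3)\ge\alpha/8 .$$

On this intersection the close paths have weight at least $\alpha^3e^y/128$. All other paths together have polymer probability at most
$$256\,\alpha^{-3}e^{-3y/4}\le e^{-y/2}.$$
Two close paths satisfy $|x_t-x'_t|\le20r^2$. So with
$$U(z)=-\frac y2\,\mathbf 1\{|z_t|>20r^2\},$$
we have $\langle e^{-U(x'-x)}\rangle'\le2$ for every close path $x$, and the close paths have polymer probability at least $1/2$.

Now integrate over the layers outside the slab. The left side of (2.2) is at least $\alpha/64$, so
$$\frac{e^{-3\theta y}}{64}\le\exp\Bigl(-\frac y2\,P\{|z_t|>20r^2\}\Bigr).$$
Since $\theta y$ is large, $P\{|z_t|>20r^2\}\le7\theta$. ∎

### 4.5. Completion of the proof

**Proposition 4.3.** *There is $r_*\ge r_0$ such that (4.13) holds whenever $r_*\le r\le n$.*

*Proof.* Fix $n$ and use downward induction on $r$. Put
$$\theta=r^{-1/3},\qquad r_1=\lceil\exp\{(\log r)^4\}\rceil,\qquad u=21r_1^2 .$$
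We claim that, if $r$ is large,
$$P\{|z_{n-r}|>u\}\le\theta/2.\tag{4.20}$$
If $n<r_1$, this follows from (3.1). Otherwise (4.13) holds for $r_1$ by the induction hypothesis. Proposition 4.2 at time $n-r_1$, together with (3.1), then bounds the probability by $C\exp\{-c(\log r)^{4/3}\}+4r_1^{-3}$. This proves (4.20).

Let $\mu_0$ be the endpoint distribution of the polymer of length $n-r$. Let $e^{V(p)+M_r}$ be the partition function of the last $r$ layers, started at $p$ and with free endpoint. The field $V$ is centered and independent of $\mu_0$, and $V(p)+|p|^2/2$ is convex. We have
$$M_n-M_{n-r}=M_r+E\Gamma,\qquad\Gamma=\log\int e^Vd\mu_0 .$$
By Lemma 4.3(c), it suffices to show that $E\Gamma\le Cr^{2/3}$.

Given $\omega$, the law of $x_{n-r}$ for the polymer of length $n$ is $\mu=e^{V-\Gamma}\mu_0$. Partition the plane into squares $B$ of side $u$. Let $B^+$ be the union of $B$ and its eight neighbors. For $h>0$, apply (2.2) to $U=h\mathbf 1\{|z_{n-r}|>u\}$. By (4.20),
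$$E\sum_B\frac{\mu(B)}{\mu(B^+)+e^{-h}}\le e^{\theta h/2}.$$
Multiply by $\theta e^{-\theta h}$ and integrate over $h>0$. On the left, keep only the values of $h$ with $e^{-h}\le\mu(B^+)$. This gives
$$E\sum_B\mu(B)\,\mu(B^+)^{\theta-1}\le4,\tag{4.21}$$
where squares of zero mass are omitted.

Let $S=\sum_B\mu(B)^\theta$. It is finite almost surely, because the unnormalized weights of the squares have means with Gaussian decay. Put $\eta=18^{-1/\theta}$. The squares with $\mu(B)<\eta\mu(B^+)$ contribute at most
$$\frac1{18}\sum_B\mu(B^+)^\theta\le \frac S2$$
to $S$. Every other square contributes at most $\eta^{-1}$ times its term in (4.21). Hence $ES\le8/\eta$, and $E\log S\le C/\theta$.

The quantity $\log S+\theta\Gamma=\log\sum_B(\int_Be^Vd\mu_0)^\theta$ is a convex function of the centered field $V$. So Jensen's inequality gives
$$E\log\sum_B\mu_0(B)^\theta\le\theta E\Gamma+C/\theta.\tag{4.22}$$

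In the other direction, (4.4) and (4.1) imply
$$E\,e^{2\theta\sup_BV}\le CE\int_{B^+}e^{2\theta V(p)}\,dp\le Cu^2e^{C\theta^2r}.$$
Since $2\theta\le1$ and $\mu_0(B)\le1$,
$$e^{2\theta\Gamma}\le\sum_B\mu_0(B)^{\theta}\,e^{2\theta\sup_BV}.$$
Take logarithms and expectations, apply Jensen's inequality given $\mu_0$, and use (4.22):
$$2\theta E\Gamma\le\theta E\Gamma+C/\theta+C\log u+C\theta^2r .$$
Thus $E\Gamma\le Cr^{2/3}$. The constants do not depend on the stage of the induction, so the proof is complete if $r_*$ is large. ∎

We can now prove Theorem 2.2. It is enough to consider large $u$. Let $r=\lfloor\sqrt{u/21}\rfloor$. If $n<r$, then (2.4) follows from (3.1). Otherwise put $s=\min\{t,n-r\}$, so that $0\le t-s\le r$. Then
$$P\{|z_t|>u\}\le P\{|z_s|>20r^2\}+P\{|z_t-z_s|>r^2\}.$$
Propositions 4.2 and 4.3 bound the first term by $C\exp\{-c(\log r)^{1/3}\}$, and (3.1) bounds the second by $4r^{-3}$. ∎

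## 5. Proofs of Theorem 2.3 and the Corollaries

### 5.1. Proof of Corollary 2.1

Let $\ell=t-s\ge1$ and $u=\ell^{1/4}$. Separate the event $\{|z_s|\le u,\ |z_t|\le u\}$ from its complement. On the complement use Cauchy–Schwarz, (3.1) and Theorem 2.2:
$$E|z_t-z_s|\le2u+\sqrt{4\ell}\,\bigl(P\{|z_s|>u\}+P\{|z_t|>u\}\bigr)^{1/2}\le C\sqrt\ell\,\exp\{-c(\log\ell)^{1/3}\}.$$
Substitution in (2.3) gives (2.5). For (2.6), take $k=1$ and $t_1=n$, and integrate the density over the disk. Any $c'$ less than half of the constant $c$ in (2.5) will do. ∎

### 5.2. Proof of Theorem 2.3

Let $b(\ell)$ be $\pi$ times the factor in (2.5) that corresponds to a gap $\ell$. Then
$$P\{|x_{t_1}|\le1,\dots,|x_{t_k}|\le1\}\le\prod_{i=1}^kb(\ell_i),\qquad\text{and}\qquad \Sigma:=\sum_{\ell\ge1}b(\ell)<\infty .$$
Expand the product
$$e^{\varepsilon N_n}=\prod_{t=1}^n\bigl(1+(e^\varepsilon-1)\mathbf 1\{|x_t|\le1\}\bigr)$$
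and take expectations:
$$E[Z_n^\varepsilon/Z_n]=E[e^{\varepsilon N_n}]\le\sum_{k\ge0}\bigl((e^\varepsilon-1)\Sigma\bigr)^k .$$
Define $\varepsilon_0$ by $(e^{\varepsilon_0}-1)\Sigma=1/2$. This gives (2.7). By Markov's inequality and the Borel–Cantelli lemma, almost surely $1\le Z_n^{\varepsilon_0}/Z_n\le n^2$ for all large $n$. Hence $\varepsilon_c\ge\varepsilon_0>0$.

For finiteness, restrict $Z_n^\varepsilon$ to the paths that stay in the unit disk. These have probability at least $e^{-Cn}$ for the free walk, so Jensen's inequality gives $E\log Z_n^\varepsilon\ge(\varepsilon-C)n$. On the other hand, $M_n\le R(0)n/2$. By (4.1), both logarithms are almost surely within $o(n)$ of their means. So $\varepsilon_c\le C+R(0)/2$. ∎

### 5.3. Proof of Corollary 2.2

Since $Z_n^\varepsilon\ge Z_n$, Cauchy–Schwarz and (2.7) give, for every event $\mathcal A$,
$$P^\varepsilon(\mathcal A)\le E[e^{\varepsilon N_n}\mathbf 1_{\mathcal A}]\le\sqrt{2P(\mathcal A)} .$$
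Apply this to the event $\{N_n\ge k\}$, which has $P$-probability at most $2e^{-\varepsilon_0k}$, and to the event in (2.6). ∎
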